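\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\Np}{\mathrm N\mathfrak p}
\newcommand{\Kb}{\overline K}
\newcommand{\ud}{\overline{d}}
\newcommand{\ld}{\underline{d}}

\title{Primitive points on quadratic twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

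\begin{document}

\begin{abstract}
Lang and Trotter conjectured that a point of infinite order on an elliptic curve generates the group of points modulo $p$ for a positive proportion of the primes $p$, unless a Galois-theoretic obstruction prevents it. Let $E/\Q$ be a Serre curve. We prove that, apart from fewer than $2000$ quadratic twists of $E$, every point of infinite order on every twist is a generator for a set of primes of positive upper density. For an arbitrary elliptic curve over a number field we prove the corresponding statement with finitely many exceptional twists, unconditionally in the CM case and under GRH in general. In the same generality, the differences between the conjectural density and the upper density have a bounded sum over all twists. The method also applies to simple abelian varieties, and it lowers the rank in a theorem of Gupta and Murty from $18$ to $7$.
\end{abstract}

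\maketitle

\section{Introduction}

\subsection{Points that generate the reductions}

Let $E$ be an elliptic curve over a number field $K$, and let $P\in E(K)$ have infinite order. We say that $P$ is \emph{primitive} modulo a prime $\p$ of good reduction if $(P\bmod\p)$ generates $E(\F_\p)$, and we write $S(P)$ for the set of these primes.

Whether a prime number $\ell$ divides the index of $\langle P\bmod\p\rangle$ is decided by the Frobenius at $\p$ in the field of $\ell$-division points of $P$. Imposing the resulting conditions for all $\ell$ defines a closed subset of the absolute Galois group, whose Haar measure we call $\delta(P)$ (see Section \ref{sec:conditions}). Lang and Trotter \cite{LT} conjectured that $S(P)$ has density $\delta(P)$. The upper density is at most $\delta(P)$, and $S(P)$ is finite if $\delta(P)=0$, see \cite{JPS}. The problem is to show that $S(P)$ is large, or at least infinite, when $\delta(P)>0$.

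\subsection{History of the problem}

For one prime $\ell$ at a time, questions of this kind are well understood. For example, Jones and Rouse \cite{JR} and Lombardo and Perucca \cite{LP} computed the density of the primes for which the order of a point is coprime to $\ell$. Treating all $\ell$ together is much harder.

For the multiplicative group this is Artin's primitive root conjecture, which Hooley \cite{Hoo} proved under the Generalized Riemann Hypothesis (GRH). Gupta and Murty \cite{GM1} found that several independent bases cannot all fail to be primitive roots infinitely often, and Heath-Brown \cite{HB} deduced that at most two prime bases fail. Infinitude for every admissible integer base is the subject of the recent preprint \cite{OAI2}.

For elliptic curves even GRH leaves the problem open. Gupta and Murty \cite{GM2} treated CM curves over $\Q$ under GRH, for the primes that split in the CM field. They also showed that on a CM curve of rank at least $6$ one of finitely many points is primitive infinitely often. Without CM they needed to replace $P$ by a subgroup of rank at least $18$, again under GRH; see also \cite{AGM}. To our knowledge, no point on a curve without CM was known to be primitive for infinitely many primes, even under GRH (cf.\ \cite{Mor,JPS}).

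\subsection{Quadratic twists}

We prove an elliptic counterpart of Heath-Brown's theorem, in which quadratic twists take the place of the prime bases. Recall that $E/\Q$ is a \emph{Serre curve} if its adelic Galois image has index $2$ in $\GL_2(\widehat\Z)$. Almost all elliptic curves over $\Q$ are Serre curves \cite{Jon}.

\begin{thm}\label{thm:serre}
Let $E/\Q$ be a Serre curve. With fewer than $2000$ exceptions, every quadratic twist $E'$ of $E$ has the following property: each point of infinite order in $E'(\Q)$ is primitive modulo a set of primes of positive upper density.
\end{thm}

\begin{cor}\label{cor:example}
Let $f(x)=4x^3-4x+1$. For all but finitely many integers $t$, the point $(t,1)$ on the elliptic curve $f(t)y^2=f(x)$ is primitive modulo infinitely many primes.
\end{cor}

For general curves we consider the following condition, which Serre curves satisfy:
\begin{equation}\label{star}
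\text{some $\sigma\in\Gal(\Kb/K)$ has no eigenvalue $\pm1$ on $E[\ell]$, for any prime $\ell$.}\tag{$*$}
\end{equation}

\begin{thm}\label{thm:twists}
Let $E$ be an elliptic curve over a number field $K$. Suppose that $E$ has CM over $\Kb$, or that $E$ satisfies \eqref{star}, or that GRH holds. Then for all but finitely many quadratic twists $E'$ of $E$, the set $S(P)$ has positive upper density for every $P\in E'(K)$ of infinite order with $\delta(P)>0$. Under \eqref{star} the requirement $\delta(P)>0$ can be omitted.
\end{thm}

\subsection{The value of the density, and abelian varieties}

Let $A/K$ be a geometrically simple abelian variety of dimension $g$. We say that $P\in A(K)$ is \emph{indivisible} modulo $\p$ if $(P\bmod\p)\notin\ell A(\F_\p)$ for every prime $\ell$ dividing $\#A(\F_\p)$; for elliptic curves this variant of the problem is considered in \cite{BP}. A point is primitive if and only if it is indivisible and $A(\F_\p)$ is cyclic. Write $S'(P)$ for the set of primes modulo which $P$ is indivisible, and $\delta'(P)$ for its conjectural density.

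The next results involve two constants $r$ and $C$. For $g=1$ we take $r=31$ and $C=480$, which may be replaced by $r=7$ and $C=24$ under GRH. For $g\geqslant2$ we take $r=160g^4$ and $C=80g^3(r-1)$.

\begin{thm}\label{thm:defect}
Let $\chi_1,\dots,\chi_n$ be distinct characters $\Gal(\Kb/K)\to\{\pm1\}$, and let $P_i$ be a point of infinite order on the twist $A^{\chi_i}/K$. Write $\ud$ for the upper density.
\begin{enumerate}
\item We have $\sum_{i}\big(\delta'(P_i)-\ud(S'(P_i))\big)\leqslant2C$. Moreover, only finitely many twists of $A$ have a point $P$ of infinite order with $\delta'(P)>0$ and $\ud(S'(P))=0$.
\item If $g=1$, and if $A$ has CM over $\Kb$ or GRH holds, we also have $\sum_{i}\big(\delta(P_i)-\ud(S(P_i))\big)\leqslant2C$.
\end{enumerate}
\end{thm}

All summands are non-negative. So under GRH, apart from at most $48/\varepsilon$ twists of a given elliptic curve, the Lang--Trotter constant of every point is within $\varepsilon$ of the upper density.

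\subsection{Further results}

For points with many Galois conjugates there are no exceptions, and we can bound the lower density $\ld$.

\begin{thm}\label{thm:orbit}
Let $K/K_0$ be a Galois extension of number fields, let $A/K_0$ be a geometrically simple abelian variety, and suppose that the conjugates of $P\in A(K)$ generate a group of rank $R\geqslant1$. Then, for the primes of $K$,
\[
\ld(S'(P))\geqslant\delta'(P)-C/R\,.
\]
If $g=1$, and if $A$ has CM over $\Kb$ or GRH holds, then $\ld(S(P))\geqslant\delta(P)-C/R$.
\end{thm}

For subgroups of large rank we obtain the exact density.

\begin{thm}\label{thm:rank}
Let $A/K$ be a geometrically simple abelian variety, and let $\Gamma\subseteq A(K)$ have rank at least $r$. The set of primes $\p$ such that $\Gamma$ surjects onto $A(\F_\p)$ has the conjectural density $\delta(\Gamma)$.
\end{thm}

For $g\geqslant2$ this appears to be new even under GRH; a weaker condition on the quotient is studied in \cite{HT}.

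\subsection{The method and its limits}

The results stated without GRH rely on a recent preprint of Liu \cite{Liu}, which extends the quasi-Riemann hypothesis of \cite{OAI1} to all number fields (Theorem \ref{thm:liu}). Its conclusion is of course a consequence of GRH.

Hooley's method then handles the primes $\ell$ up to a small power of $\Np$. We have no control on the larger primes $\ell$ for any single point. However, the reductions of all twists at $\p$ are one of only two groups, and the order of each has boundedly many large prime factors. We show that, for almost all $\p$, such a factor can spoil only boundedly many independent points (Proposition \ref{prop:key}). Points on distinct twists are always independent, so no assumption on Mordell--Weil ranks is needed. The idea of playing independent elements against each other is that of \cite{GM1,GM2,HB}; here it is applied to almost all primes, rather than to primes produced by a sieve.

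We do not prove the full conjecture. In Theorems \ref{thm:serre}--\ref{thm:defect} we cannot identify the exceptional twists, and we do not show that the densities exist. For curves without CM, GRH is needed only to exclude large non-cyclic subgroups, and a zero-free half-plane $\operatorname{Re}s>\theta$ with $\theta<5/6$ would suffice (with $C=480$).

\subsection{Notation}

We write $G=\Gal(\Kb/K)$ and denote by $\mu$ its normalized Haar measure. The letter $\ell$ denotes a prime number. Since sets of density zero are irrelevant, a prime $\p$ of $K$ is always of degree one and outside a finite set depending on the data at hand. ``Almost all'' means outside a set of density zero. For a finite $G$-set $Y$, the number of fixed points of $\sigma$ is $\fix_Y(\sigma)$. The set $m^{-1}P$ consists of the points $Q$ with $mQ=P$. Implied constants may depend on the field, the abelian variety and the finitely many points under consideration.

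\section{Galois conditions and conjectural densities}\label{sec:conditions}

From now on $A/K$ is a geometrically simple abelian variety of dimension $g$.

\subsection{The conditions at one prime}

For $\sigma\in G$ set $V_\ell(\sigma)=A[\ell]/(\sigma-1)A[\ell]$. For $P\in A(K)$ let $\kappa_P(\sigma)\in V_\ell(\sigma)$ be the class of $\sigma Q-Q$, where $Q\in\ell^{-1}P$; it does not depend on $Q$. We have
\begin{equation}\label{eq:fix}
\fix_{A[\ell]}(\sigma)=\#V_\ell(\sigma),\qquad
\fix_{\ell^{-1}P}(\sigma)=\begin{cases}\#V_\ell(\sigma)&\text{if }\kappa_P(\sigma)=0\\0&\text{otherwise.}\end{cases}
\end{equation}
If $\sigma$ is a Frobenius element at a prime $\p\nmid\ell$ of good reduction, the Kummer sequence over $\F_\p$ gives an isomorphism $A(\F_\p)/\ell A(\F_\p)\cong V_\ell(\sigma)$ which sends $(P\bmod\p)$ to $\kappa_P(\sigma)$. For a subgroup $\Gamma\subseteq A(K)$ we therefore define
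\begin{align*}
B_\ell(\Gamma)&=\{\sigma:\ \text{the $\kappa_P(\sigma)$ with $P\in\Gamma$ do not generate $V_\ell(\sigma)$}\},\\
B'_\ell(P)&=\{\sigma:\ V_\ell(\sigma)\neq0\text{ and }\kappa_P(\sigma)=0\},
\end{align*}
and $B_\ell(P)=B_\ell(\Z P)\supseteq B'_\ell(P)$. These sets are unions of conjugacy classes in a finite extension which is unramified outside $\ell$ and the primes of bad reduction. The conjectural densities are
\[
\delta(\Gamma)=1-\mu\Big(\bigcup_\ell B_\ell(\Gamma)\Big),\qquad\delta(P)=\delta(\Z P),\qquad\delta'(P)=1-\mu\Big(\bigcup_\ell B'_\ell(P)\Big).
\]

\subsection{Known results on Galois images}

\begin{thm}\label{thm:images}
\leavevmode
\begin{enumerate}
\item \textup{(Serre \cite{Se86}, see also \cite[Th\'eor\`eme 3]{Win})} There is an integer $c\geqslant1$ such that for every $z\in\widehat\Z^\times$ some element of $G$ acts on $A(\Kb)_{\mathrm{tors}}$ as multiplication by $z^c$.
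\item \textup{(Ribet \cite{Rib}, see also \cite[Theorem 1]{Ber})} If $P_1,\dots,P_m\in A(K)$ are independent over $\End_{\Kb}(A)$, then for all large $\ell$ the Kummer map identifies the Galois group of $K(\ell^{-1}P_1,\dots,\ell^{-1}P_m)$ over $K(A[\ell])$ with $A[\ell]^m$.
\item \textup{(Serre \cite{Se72})} If $g=1$ and $\ell$ is large, the image of $G$ in $\Aut A[\ell]$ is $\GL_2(\F_\ell)$ if $A$ has no CM. Otherwise it contains a subgroup of bounded index in a Cartan subgroup. In both cases $G$ has $O(1)$ orbits on $A[\ell]$.
\end{enumerate}
\end{thm}

Since $A$ is geometrically simple, part (2) applies to any single point of infinite order.

\subsection{Majorants}

We bound the sets just defined by combinations of permutation characters, so that only Dedekind zeta functions will be needed. Set $w=1$ if $g=1$, and $w=8g^2$ otherwise. We call \emph{standard} the following families $(B_\ell)_\ell$:
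\begin{itemize}
\item for $g=1$, the family $B_\ell(P)$, where $P$ has infinite order;
\item for $g\geqslant2$, the family $B'_\ell(P)$, where $P$ has infinite order, and the family $B_\ell(\Gamma)$, where $\Gamma$ is generated by $2g$ points independent over $\End_{\Kb}(A)$.
\end{itemize}

\begin{lem}\label{lem:majorant}
Let $(B_\ell)$ be a standard family. For all large $\ell$ there is a function $\phi_\ell=\sum_Yc_Y\fix_Y$ on $G$ such that
\[
\phi_\ell\geqslant\mathbf 1_{B_\ell},\qquad\int_G\phi_\ell\,d\mu\ll\frac{\log\ell}{\ell^2},\qquad\sum_Y|c_Y|\cdot\#Y\ll\ell^w .
\]
Here the $c_Y$ are rational, and the $Y$ are $G$-sets with at most $\ell^{8g^2}$ elements, unramified outside $\ell$ and the primes of bad reduction.
\end{lem}

\begin{proof}
If $g=1$, take
\begin{equation}\label{eq:phi}
\phi_\ell=\frac1\ell\Big(\fix_{\ell^{-1}P}-1+\frac{\fix_{A[\ell]}-1}{\ell-1}\Big).
\end{equation}
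We evaluate it with \eqref{eq:fix}. If $V_\ell(\sigma)=0$, then $\phi_\ell(\sigma)=0$. If $V_\ell(\sigma)$ has dimension one, then $\phi_\ell(\sigma)$ is $1$ or $0$ according as $\kappa_P(\sigma)$ vanishes or not. If it has dimension two, then $\phi_\ell(\sigma)\geqslant1$. The integral of $\fix_Y$ is the number of orbits on $Y$, so Theorem \ref{thm:images} gives $\int\phi_\ell\,d\mu\ll\ell^{-2}$. The last bound is clear.

Now let $g\geqslant2$. The image of $G$ in $\Aut A[\ell]$ contains at least $(\ell-1)/c$ scalars, and at most $2g$ scalar multiples of a given matrix have the eigenvalue $1$. Hence $V_\ell(\sigma)\neq0$ with probability $O(1/\ell)$. Given the action of $\sigma$ on $A[\ell]$, the classes $\kappa_{P_i}(\sigma)$ are independent and uniformly distributed in $V_\ell(\sigma)$, by Theorem \ref{thm:images}(2). In a non-zero space of dimension at most $2g$, a random vector vanishes with probability at most $1/\ell$, and $2g$ random vectors lie in a hyperplane with probability at most $2/\ell$. Thus $\mu(B_\ell)\ll\ell^{-2}$.

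Let $\mathcal G$ be the Galois group over $K$ of the field generated by the $\ell$-division points of the given points, so that $\#\mathcal G\leqslant\ell^{8g^2}$. Whether $\sigma\in\mathcal G$ lies in $B_\ell$ depends only on the group $\langle\sigma\rangle$. Indeed, $V_\ell(\sigma)$ is the space of coinvariants of this group, and the cocycle of each point induces a homomorphism $\langle\sigma\rangle\to V_\ell(\sigma)$. Let $Z$ range over the cyclic subgroups generated by elements of $B_\ell$, and set
\[
\phi_\ell=\sum_Z\frac{\fix_{\mathcal G/Z}}{[\mathcal G:Z]} .
\]
As the collection of the $Z$ is stable under conjugation, $\phi_\ell(\sigma)$ is the number of $Z$ containing $\sigma$. Each $Z$ has $\gg\#Z/\log\ell$ generators, whence $\int\phi_\ell\,d\mu\ll\mu(B_\ell)\log\ell$. Finally, there are at most $\#\mathcal G$ subgroups $Z$.
\end{proof}

\section{The small primes $\ell$}

\subsection{The zero-free half-plane}

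\begin{thm}[Liu {\cite[Main theorem]{Liu}}]\label{thm:liu}
The Dedekind zeta function of every number field has no zeros with $\operatorname{Re}s>7/8$.
\end{thm}

We fix $\theta\in[1/2,1)$ such that no Dedekind zeta function vanishes for $\operatorname{Re}s>\theta$, and choose parameters as follows:
\[
\begin{array}{l|cccc}
&\theta&\lambda&k&r\\\hline
g=1&7/8&0.062&16&31\\
g=1,\text{ under GRH}&1/2&0.24&4&7\\
g\geqslant2&7/8&1/(80g^2)&80g^3&160g^4
\end{array}
\]
In each case $C=k(r-1)$, and the following inequalities hold:
\begin{equation}\label{eq:parameters}
(w+1)\lambda+\theta<1,\qquad(k+1)\lambda>g,\qquad(g-\lambda)\Big(\frac1g+\frac2r\Big)<1 .
\end{equation}

\begin{lem}\label{lem:pnt}
Let $Y$ be a $G$-set with at most $\ell^{8g^2}$ elements, unramified outside $\ell$ and a fixed finite set. For $x\geqslant\ell$ we have
\[
\sum_{\Np\leqslant x,\ \p\nmid\ell}\fix_Y(\Frob_\p)\log\Np=x\int_G\fix_Y\,d\mu+O\big(\#Y\cdot x^\theta\log^2x\big).
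\]
\end{lem}

\begin{proof}
We may suppose that $Y$ is transitive. It then corresponds to an extension $F/K$, of degree $n\ll\#Y$ over $\Q$. Boundedly many primes ramify in $F$, and their product is $O(\ell)$, so the standard bound for the different gives $\log|d_F|\ll n\log\ell$, see \cite[\S1]{Se81}.

The non-trivial zeros of $\zeta_F$ satisfy $1-\theta\leqslant\operatorname{Re}\rho\leqslant\theta$, and $O(\log|d_F|+n\log(|t|+2))$ of them have $|\operatorname{Im}\rho-t|\leqslant1$. The explicit formula of \cite{LO}, truncated at height $x$, gives $\psi_F(x)=x+O(nx^\theta\log^2x)$ for the Chebyshev function of $F$ (see also \cite{FSW}). The number of primes of $F$ of degree one above an unramified $\p$ is $\fix_Y(\Frob_\p)$. All other terms of $\psi_F(x)$ contribute $O(n\sqrt x\log x)$.
\end{proof}

\subsection{The density of the truncated conditions}

\begin{prop}\label{prop:small}
For each $\ell$ let $B_\ell\subseteq G$ be a union of conjugacy classes in a finite extension unramified outside $\ell$ and a fixed finite set. Suppose that, for large $\ell$, the sets $B_\ell$ are covered by finitely many standard families attached to twists of $A$. Let $W\subseteq G$ be open, closed and stable under conjugation. Then the set of primes $\p$ such that
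\[
\Frob_\p\in W\qquad\text{and}\qquad\Frob_\p\notin B_\ell\ \text{ for all }\ell\leqslant\Np^\lambda
\]
has density $\mu(W\setminus\bigcup_\ell B_\ell)$.
\end{prop}

\begin{proof}
If we impose the conditions only for $\ell\leqslant y$, the Chebotarev theorem gives the density $\mu(W\setminus\bigcup_{\ell\leqslant y}B_\ell)$. This tends to the asserted value as $y\to\infty$. Let $y$ be large. By Lemmas \ref{lem:majorant} and \ref{lem:pnt}, the number of $\p$ with $\sqrt x<\Np\leqslant x$ and $\Frob_\p\in B_\ell$ for some $y<\ell\leqslant x^\lambda$ is
\[
\ll\frac1{\log x}\sum_{y<\ell\leqslant x^\lambda}\Big(\frac{x\log\ell}{\ell^2}+\ell^wx^\theta\log^2x\Big)\ll\frac{x}{\sqrt y\,\log x}+x^{(w+1)\lambda+\theta}\log x .
\]
By \eqref{eq:parameters}, these primes have upper density $O(y^{-1/2})$.
\end{proof}

For a point $P$ of infinite order, let $T'(P)$ be the set of $\p$ such that $\Frob_\p\notin B'_\ell(P)$ for all $\ell\leqslant\Np^\lambda$. For $g=1$ define $T(P)$ in the same way, using $B_\ell(P)$. By Proposition \ref{prop:small}, these sets have densities $\delta'(P)$ and $\delta(P)$.

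\section{The large primes $\ell$}

\subsection{Subgroups with small reduction}

For $g=1$ the following bound goes back to Gupta and Murty \cite{GM2}. In general we use an interpolation determinant.

\begin{lem}\label{lem:count}
Let $L/K$ be a finite extension, and let $\Gamma\subseteq A(L)$ be free of rank $r$. For $z\geqslant1$, the number of primes $\PP$ of $L$ with $\#(\Gamma\bmod\PP)\leqslant z$ is $O(z^{1/g+2/r})$.
\end{lem}

\begin{proof}
Fix a projective embedding of $A$. The forms of degree $D$, restricted to $A$, make up a space of dimension $M\asymp D^g$. Choose $D\asymp z^{1/g}$ such that $M\geqslant2z$. Let $\Gamma(b)$ be the set of elements whose coordinates in a fixed basis of $\Gamma$ lie in $[0,b]$.

We use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Phi}. It says that if $\Sigma\ni0$ is a finite set, and a form of degree $D$ vanishes on the $g$-fold sum $\Sigma+\dots+\Sigma$ but not on $A$, then $\#((\Sigma+A')/A')\ll D^{g-\dim A'}$ for some abelian subvariety $A'\neq A$. In our case $A'=0$. Taking $\Sigma=\Gamma(b)$ for a suitable integer $b\asymp z^{1/r}$, we see that a form of degree $D$ which vanishes on $\Gamma(gb)$ vanishes on $A$. So there are monomials $m_1,\dots,m_M$ of degree $D$, and points of $\Gamma(gb)$ with coordinate vectors $x_1,\dots,x_M$ over $L$, such that
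\[
\Delta=\det\big(m_i(x_j)\big)\neq0 .
\]

At a place $v$ of $L$ we have $|\Delta|_v\leqslant\prod_j\|x_j\|_v^D$, with an additional factor $M!$ if $v$ is archimedean. Let $\PP$ be one of the primes to be counted, outside a fixed finite set, and scale the $x_j$ to have $\PP$-adic norm one. Modulo $\PP$ the columns of the matrix lie on at most $z$ lines. Hence the scaled determinant has valuation at least $M-z\geqslant M/2$. The points have Weil height $O(b^2)$, so the product formula gives
\[
\frac M2\sum_\PP\log\mathrm N\PP\ll M\log M+MDb^2\ll Mz^{1/g+2/r}.\qedhere
\]
\end{proof}

\subsection{Points on twists}

For a character $\chi:G\to\{\pm1\}$ we identify $A^\chi(K)$ with the group of $P\in A(\Kb)$ such that $\sigma P=\chi(\sigma)P$ for all $\sigma$. A \emph{twisted point} is a point of infinite order in one of these groups, and its \emph{sign} at $\p$ is $\chi(\Frob_\p)$. The sets $B_\ell(P)$, $S(P)$, $T(P)$ and their variants always refer to $A^\chi$. Twisted points with distinct characters are linearly independent, because they lie in distinct eigenspaces of $A(\Kb)\otimes\Q$.

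For $s=\pm1$ let $A_\p^s$ be the kernel of $\Frob_\p-s$ on $A(\overline\F_\p)$. Its order is at most $(1+\sqrt{\Np})^{2g}$. After choosing a prime of $\Kb$ above $\p$, we may identify $A^\chi(\F_\p)$ with $A_\p^s$, where $s=\chi(\Frob_\p)$, compatibly with the reduction of points.

Let $D(P)$ be the set of $\p$ for which there is a prime $\ell>\Np^\lambda$ dividing $\#A_\p^s$ such that $(P\bmod\p)\in\ell A_\p^s$, where $s$ is the sign of $P$ at $\p$. Then
\begin{equation}\label{eq:S'}
S'(P)=T'(P)\setminus D(P).
\end{equation}

\begin{prop}\label{prop:key}
Let $P_1,\dots,P_n$ be twisted points. For almost all $\p$ and for each $s=\pm1$, the points $P_i$ that have sign $s$ at $\p$ and satisfy $\p\in D(P_i)$ are contained in the union of $k$ subgroups of $A(\Kb)$ of rank less than $r$. In particular, if the $P_i$ are linearly independent, there are at most $C$ such points for each sign.
\end{prop}

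\begin{proof}
Since $(k+1)\lambda>g$, at most $k$ primes $\ell>\Np^\lambda$ divide $\#A_\p^s$ once $\Np$ is large. It suffices to show that, for almost all $\p$ and every such $\ell$, the points of sign $s$ that reduce into $\ell A_\p^s$ generate a group of rank less than $r$.

If this fails at $\p$, then $r$ independent points among the $P_i$ generate a group $\Gamma$ whose reduction has order at most $\#A_\p^s/\ell\ll\Np^{g-\lambda}$. There are finitely many possibilities for $\Gamma$. Apply Lemma \ref{lem:count} over the field generated by the $P_i$. The number of such $\p$ with $\Np\leqslant x$ is $O(x^{(g-\lambda)(1/g+2/r)})$, which is $o(x/\log x)$ by \eqref{eq:parameters}.
\end{proof}

\subsection{Large non-cyclic subgroups}

Now let $A=E$ be an elliptic curve. For $s=\pm1$ let $\mathcal N_s$ be the set of $\p$ such that $E_\p^s$ contains $(\Z/\ell\Z)^2$ for some $\ell>\Np^\lambda$. If the twisted point $P$ has sign $s$ at $\p$, then
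\begin{equation}\label{eq:S}
\p\in S(P)\quad\Longleftrightarrow\quad\p\in T(P)\ \text{ and }\ \p\notin D(P)\cup\mathcal N_s .
\end{equation}

Over $\Q$, part (1) of the next lemma is known from the cyclicity problem: it is due to Serre under GRH, to Cojocaru \cite{Coj} for $\theta=3/4$, and to Murty \cite{Mur} for CM curves. Our use of class polynomials follows Elkies \cite{Elk}. Part (2) is what makes Theorem \ref{thm:serre} unconditional.

\begin{lem}\label{lem:cyclic}
\leavevmode
\begin{enumerate}
\item If $E$ has CM over $\Kb$, or if we can take $\theta<5/6$, then $\mathcal N_1$ and $\mathcal N_{-1}$ have density zero.
\item The intersection $\mathcal N_1\cap\mathcal N_{-1}$ always has density zero.
\end{enumerate}
\end{lem}

\begin{proof}
We count primes with $\sqrt x<\Np\leqslant x$, and we write $\pi$ for the Frobenius endomorphism of $E$ modulo $\p$. If $\p\in\mathcal N_s$, then $(\pi-s)/\ell$ is an endomorphism for some $\ell>x^{\lambda/2}$.

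\emph{The CM case.} Let $\mathcal O$ be the ring of integers of the CM field. If $\p$ is supersingular, then $\pi$ has trace zero, which forces $\ell\mid2$. If $\p$ is ordinary, then $\pi\in s+\ell\mathcal O$ and $\pi\neq s$, which leaves $O(x/\ell^2)$ possibilities for $\pi$. Since $\pi$ determines $\Np$, summing over $\ell$ gives $O(x^{1-\lambda/2})$ primes.

\emph{The non-CM case.} A prime at which $\Frob_\p$ acts as $\pm1$ on $E[\ell]$ acts trivially on the $G$-set $Y=\GL_2(\F_\ell)/\{\pm1\}$, which is transitive for large $\ell$. By Lemma \ref{lem:pnt} there are $O(x/\ell^4+x^\theta\log x)$ such primes. For any fixed $\eta<1-\theta$, the primes $\ell\leqslant x^\eta$ therefore account for $o(x/\log x)$ elements of $\mathcal N_{\pm1}$.

We claim that, for fixed $\eta'>1/6$, there are $o(x/\log x)$ primes $\p$ such that $(\pi-u)/m$ is an endomorphism for some integers $u$ and $m>x^{\eta'}$. This endomorphism is not an integer, because $\Np$ is prime, and its discriminant has absolute value at most $X=4x^{1-2\eta'}$. By Deuring's lifting theorem \cite[Chapter 13, \S5]{Lan}, $\p$ divides $H_d(j)$ for some negative discriminant $d$ with $|d|\leqslant X$. Here $H_d$ is the Hilbert class polynomial and $j=j(E)$.

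The number $H_d(j)$ is non-zero, so the number of primes $\p$ dividing it is bounded by a constant times its height. The roots of $H_d$ are algebraic integers indexed by the reduced forms $(a_1,a_2,a_3)$ of discriminant $d$, and the corresponding root has absolute value at most $\exp(O(\sqrt{|d|}/a_1))$. Hence the sum of the heights of the numbers $H_d(j)$ is
\[
\ll\sum_{\substack{|a_2|\leqslant a_1\leqslant a_3\\3a_1a_3\leqslant X}}\frac{\sqrt X}{a_1}\ll X^{3/2}\log x\ll x^{3/2-3\eta'}\log x ,
\]
which proves the claim.

If $\theta<5/6$, we get (1) by choosing $1/6<\eta=\eta'<1-\theta$. For (2) take $\eta=1/10<1-7/8$. For all but $o(x/\log x)$ of the primes in $\mathcal N_1\cap\mathcal N_{-1}$ there are $\ell,\ell'>x^{1/10}$ such that $\pi$ acts as $1$ on $E[\ell]$ and as $-1$ on $E[\ell']$. These primes are distinct, so $\pi$ acts on $E[\ell\ell']$ as an integer. We conclude by the claim with $m=\ell\ell'$ and $\eta'=1/5$.
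\end{proof}

\section{Bounds for the density}

\begin{proof}[Proof of the inequalities in Theorem \ref{thm:defect}]
By Proposition \ref{prop:key}, almost every prime lies in at most $2C$ of the sets $D(P_i)$. Lower density is superadditive, so $\sum_i\ld(D(P_i))\leqslant2C$. Since $T'(P_i)$ has density $\delta'(P_i)$, formula \eqref{eq:S'} gives
\[
0\leqslant\delta'(P_i)-\ud(S'(P_i))=\ld\big(T'(P_i)\cap D(P_i)\big)\leqslant\ld(D(P_i)),
\]
and we sum over $i$. In part (2), by \eqref{eq:S} and Lemma \ref{lem:cyclic}(1), the sets $S(P_i)$ and $T(P_i)\setminus D(P_i)$ agree up to density zero, so the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Let $n=[K:K_0]$, let $\gamma$ range over $\Gal(K/K_0)$, and let $\mathcal V\subseteq A(K)\otimes\mathbb R$ be the span of the $\gamma P$. We first show that a subspace $\mathcal V'$ contains $\gamma P$ for at most $n\dim\mathcal V'/R$ values of $\gamma$.

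The form $f\mapsto\sum_\gamma f(\gamma P)^2$ on the dual of $\mathcal V$ is positive definite and Galois invariant. It induces an invariant scalar product on $\mathcal V$ such that $\sum_\gamma\langle\gamma P,v\rangle^2=\langle v,v\rangle$ for all $v$. Summing over an orthonormal basis of $\mathcal V$, we find that each $\gamma P$ has squared length $R/n$. Summing over an orthonormal basis of $\mathcal V'$ then gives the assertion.

Apply Proposition \ref{prop:key} over $K$ to the points $\gamma P$, all of which have sign $1$. Almost every $\p$ lies in $D(\gamma P)$ for at most $k(r-1)n/R=Cn/R$ values of $\gamma$. As $A$ is defined over $K_0$, we have $D(\gamma P)=\gamma D(P)$, so these $n$ sets have the same counting function. Thus $\ud(D(P))\leqslant C/R$. We conclude by \eqref{eq:S'}, respectively by \eqref{eq:S} and Lemma \ref{lem:cyclic}(1).
\end{proof}

\begin{exa}
Suppose that $g=1$, that $G$ surjects onto $\Aut E[\ell]$ for every $\ell$, and that $P\notin\ell E(K)$ for every $\ell$. The module $E[\ell]$ is irreducible and $H^1(\GL_2(\F_\ell),E[\ell])=0$, so $G$ is transitive on $\ell^{-1}P$. The function \eqref{eq:phi} then has integral $1/(\ell(\ell-1))$, and
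\[
\delta(P)\geqslant1-\sum_\ell\frac1{\ell(\ell-1)}>0.22 .
\]
So under GRH every such point with $R\geqslant110$ is primitive modulo a set of primes of positive lower density.

To construct such points, let $y^2=f(x)$ be a Serre curve with integral coefficients. Choose large integers $t_1,\dots,t_R$ in turn, such that each $f(t_i)$ is exactly divisible by two new odd primes not dividing the discriminant. Let $K$ be generated by the $\sqrt{f(t_i)}$. Then $K$ does not contain the quadratic subfield of any $\Q(E[\ell])$. We may take for $P$ the point $\sum_i(t_i,\sqrt{f(t_i)})$, divided in $E(K)$ by the largest possible integer.
\end{exa}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The group $\Gamma$ contains a point of infinite order. Since $\End_{\Kb}(A)$ has rank at most $2g$ and $r\geqslant4g^2$, it also contains $2g$ points independent over this ring. So the sets $B_\ell(\Gamma)$ are covered by a standard family. By Proposition \ref{prop:small}, the primes $\p$ for which the index of $(\Gamma\bmod\p)$ has no prime factor $\ell\leqslant\Np^\lambda$ have density $\delta(\Gamma)$. If the index has a larger prime factor, then $\#(\Gamma\bmod\p)\ll\Np^{g-\lambda}$. By Lemma \ref{lem:count} and \eqref{eq:parameters}, this happens for a set of primes of density zero.
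\end{proof}

\section{Finiteness of the set of exceptional twists}

The densities $\delta(P)$ need not be bounded away from zero, so the inequalities of Theorem \ref{thm:defect} do not imply finiteness. Instead we satisfy the conditions at the small primes $\ell$ for many points at once. Below, $P_1,\dots,P_n$ are twisted points with characters $\chi_1,\dots,\chi_n$.

\subsection{Simultaneous conditions}

Let $N$ be a square-free integer. We say that an open set $U\subseteq G$ is \emph{flexible outside $N$} if there is a constant $a$ such that, as $y\to\infty$,
\[
\mu\{\sigma\in U:\ \sigma\text{ has no eigenvalue $\pm1$ on $A[\ell]$ for any }\ell\leqslant y,\ \ell\nmid N\}\gg(\log y)^{-a}.
\]

\begin{lem}\label{lem:positive}
Let $U$ be flexible outside $N$, and suppose that each $\chi_i$ takes a constant value $s_i$ on $U$. If $U$ is disjoint from $B'_\ell(P_i)$ for all $i$ and all $\ell\mid N$, then the primes $\p\in\bigcap_iT'(P_i)$ at which each $P_i$ has sign $s_i$ have positive density. For $g=1$ the same holds with $B_\ell$ and $T$ in place of $B'_\ell$ and $T'$.
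\end{lem}

\begin{proof}
If $\sigma$ has no eigenvalue $\pm1$ on $A[\ell]$, then $V_\ell(\sigma)=0$ for every twist of $A$. So a subset of $U$ of measure $\gg(\log y)^{-a}$ avoids the relevant sets for all $i$ and all $\ell\leqslant y$. By Lemma \ref{lem:majorant}, the sets with $\ell>y$ have total measure $O(y^{-1/2})$. Taking $y$ large, we find a subset of $U$ of positive measure that avoids all of them. Now apply Proposition \ref{prop:small} with $W=\{\sigma:\chi_i(\sigma)=s_i\text{ for all }i\}$.
\end{proof}

\begin{lem}\label{lem:flexible}
There is a square-free integer $N$, depending only on $A/K$, with the following property. For any twisted points $P_1,\dots,P_n$, let $F=K(N^{-1}P_1,\dots,N^{-1}P_n)$. Then every coset of $\Gal(\Kb/F)$ is flexible outside $N$.
\end{lem}

Note that $F/K$ is Galois, and that $F$ contains $K(A[N])$ and the fields cut out by the $\chi_i$.

\begin{proof}
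Let $c$ be as in Theorem \ref{thm:images}(1). Set $b=2(4^c-1)$ and $e=2cb$, and let $N$ be the product of the primes up to $8ge$. Fix $\ell\nmid N$ and $t\in\F_\ell^\times$. We construct $\tau\in\Gal(\Kb/F)$ which acts as $t^e$ on $A[\ell]$ and trivially on $A[\ell']$ for all $\ell'\neq\ell$.

Let $z\in\widehat\Z^\times$ lift $t$ at $\ell$ and be $1$ at the other primes. Let $u\in\widehat\Z^\times$ be $4^c$ at the odd primes and $1$ at $2$. There are squares $h,m\in G$ acting on the torsion of $A$ as $z^{2c}$ and $u$ respectively. Being squares, they fix the $P_i$. On $N^{-1}P_i$ the element $h$ acts as translation by some $v_i\in A[N]$, while $m$ acts as an affine map with linear part $u$. So the commutator $[m,h]$ acts there as translation by $(u-1)v_i$, and it is trivial on the torsion. Every prime factor of $N$ divides $b$ or is coprime to $u-1$. Hence there is an integer $j$ with $b+j(u-1)\equiv0\pmod N$, and we take $\tau=h^b[m,h]^j$.

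Thus the image of $\Gal(\Kb/F)$ in $\prod_{8ge<\ell\leqslant y}\Aut A[\ell]$ contains the product of the groups of scalars $(\F_\ell^\times)^e$. Each of these groups has at least $(\ell-1)/e$ elements, and at most $4g$ scalar multiples of a given matrix have an eigenvalue $\pm1$. So in any coset of $\Gal(\Kb/F)$ the proportion of elements with no such eigenvalue is at least
\[
\prod_{8ge<\ell\leqslant y}\Big(1-\frac{4ge}{\ell-1}\Big)\gg(\log y)^{-8ge}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:flexible-serre}
Let $E/\Q$ be a Serre curve, and let $F$ be the compositum of $\Q(E[2])$ and finitely many quadratic fields. Then every coset of $\Gal(\overline\Q/F)$ is flexible outside $2$.
\end{lem}

\begin{proof}
The image of $G$ in $\prod_{\ell\leqslant y}\GL_2(\F_\ell)$ has index at most $2$, so it contains all elements of odd order. Such an element is the square of one of its own powers. If it is trivial at $2$, it therefore lifts to a square in $G$ which fixes $E[2]$, and hence fixes $F$. For odd $\ell$ the group $\SL_2(\F_\ell)$ is generated by elements of order $\ell$. So the image of $\Gal(\overline\Q/F)$ contains $\prod_{2<\ell\leqslant y}\SL_2(\F_\ell)$.

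A matrix has an eigenvalue $\pm1$ exactly when its trace is $\pm(1+\det)$. In a coset of $\SL_2(\F_\ell)$ every trace occurs, at most $\ell^2+\ell$ times. For odd $\ell$ the proportion of matrices with no eigenvalue $\pm1$ is thus positive and at least $1-2/(\ell-1)$. The product of these proportions is $\gg(\log y)^{-2}$.
\end{proof}

\subsection{Proofs of the finiteness statements}

\begin{proof}[Proof of Theorem \ref{thm:twists} for CM curves and under GRH, and end of the proof of Theorem \ref{thm:defect}]
Take $N$ as in Lemma \ref{lem:flexible} and set $b_0=2\cdot\#(A[N]\rtimes\Aut A[N])$. Suppose that there are $n=(2C+1)b_0$ twisted points $P_i$ with distinct characters such that $\delta(P_i)>0$ and $S(P_i)$ has density zero.

The set $U_i=G\setminus\bigcup_{\ell\mid N}B_\ell(P_i)$ is non-empty, because $\delta(P_i)>0$. It is defined by the extension $K(N^{-1}P_i)$, whose degree is at most $b_0$, so $\mu(U_i)\geqslant1/b_0$. Hence some $\sigma$ lies in $2C+1$ of the sets $U_i$, and we discard the other points. With $F$ as in Lemma \ref{lem:flexible}, the coset $\sigma\Gal(\Kb/F)$ satisfies the assumptions of Lemma \ref{lem:positive}. Therefore $\bigcap_iT(P_i)$ contains a set of positive density.

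By Proposition \ref{prop:key} and Lemma \ref{lem:cyclic}(1), almost every prime in this set lies outside $\mathcal N_1\cup\mathcal N_{-1}$ and outside at least one of the $2C+1$ sets $D(P_i)$. By \eqref{eq:S} it then belongs to $S(P_i)$. So a finite union of sets of density zero has positive lower density, which is absurd.

The finiteness assertion of Theorem \ref{thm:defect}(1) follows in the same way, using $B'_\ell$, $T'$ and \eqref{eq:S'}. Lemma \ref{lem:cyclic} is then not needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:serre}, and of Theorem \ref{thm:twists} under \eqref{star}]
Here $C=480$. Let $N=2$ for a Serre curve, and otherwise take $N$ as in Lemma \ref{lem:flexible}. There is $\sigma_0\in G$ with no eigenvalue $\pm1$ on $E[\ell]$ for any $\ell\mid N$; for a Serre curve we take an element acting with order $3$ on $E[2]$. Set $H=\Gal(\Kb/K(E[N]))$. The coset $\sigma_0H$ is disjoint from $B_\ell(P)$ for every $\ell\mid N$ and every twisted point $P$.

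Let $q$ be the number of characters $G\to\{\pm1\}$ that are trivial on $H$. For a Serre curve, $q=2$. Suppose that $1000q$ twists have a point $P$ of infinite order such that $S(P)$ has density zero. Then we can select such points $P_1,\dots,P_{1000}$ whose characters have distinct restrictions to $H$.

By orthogonality, the mean of $(\sum_i\chi_i)^2$ on $\sigma_0H$ is $1000$. So there is $\sigma_1\in\sigma_0H$ with $|\sum_i\chi_i(\sigma_1)|<32$. Each sign then occurs more than $480$ times among the values $s_i=\chi_i(\sigma_1)$.

By Lemma \ref{lem:flexible-serre} or Lemma \ref{lem:flexible}, there is an open set $U$ with $\sigma_1\in U\subseteq\sigma_0H$ which is flexible outside $N$, and on which the $\chi_i$ are constant. Lemma \ref{lem:positive} gives a set of positive density of primes $\p\in\bigcap_iT(P_i)$ at which $P_i$ has sign $s_i$.

For almost all of these primes, Lemma \ref{lem:cyclic}(2) provides a sign $s$ with $\p\notin\mathcal N_s$. More than $480$ of the points have this sign at $\p$, and by Proposition \ref{prop:key} at most $480$ of those satisfy $\p\in D(P_i)$. By \eqref{eq:S}, one of the $P_i$ is primitive modulo $\p$. This contradicts the assumption that all the sets $S(P_i)$ have density zero. So there are fewer than $1000q$ exceptional twists.
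\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:example}]
The curve $E:y^2=f(x)$ is isomorphic to $y^2+y=x^3-x$, which is a Serre curve \cite[\S5.5]{Se72}. The point in the statement is the point $(t,\sqrt{f(t)})$ of $E$, seen on the twist by $f(t)$. Only finitely many torsion points of $E$ have degree at most $2$, so it has infinite order for all but finitely many $t$. By Siegel's theorem on integral points, each twist arises from only finitely many integers $t$. Now apply Theorem \ref{thm:serre}.
\end{proof}

\end{document}
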